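\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\step}[1]{\vskip 0.1in\noindent\textbf{Step #1}:}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Bounded embedded minimal surfaces]{Prescribing the Topology of Complete Bounded Embedded Minimal Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete embedded minimal surface of finite topology in $\R^3$ cannot be bounded. We show that every open connected surface, orientable or not, whose ends all have infinite genus admits a complete bounded minimal embedding. This is the existence half of a conjecture of Mart\'{\i}n, Meeks, Nadirashvili, P\'erez and Ros. The construction also shows that every Jordan curve is a uniform limit of Jordan curves which bound complete embedded minimal surfaces.
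\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a connected minimal surface without boundary in $\R^3$. It is called {\it complete} if every divergent path on it has infinite length. Calabi conjectured that a complete minimal surface is unbounded, and Nadirashvili (\cite{Nad96}) disproved this by immersing a complete minimal disk in a ball. Immersed examples are now known to be abundant. They can have any topological type (\cite{FMM12}), and they can be bounded by Jordan curves (\cite{MN07,ADFL15}). Yau (\cite{Yau00}) asked what remains true for embedded surfaces.

{\it Surfaces in this paper need not be orientable, a compact minimal surface is connected and has nonempty boundary, and an embedding is a homeomorphism onto its image.}

Embeddedness restricts the topology. Colding-Minicozzi (\cite{CM08}) proved that a complete embedded minimal surface of finite topology is proper, hence unbounded. Meeks-P\'erez-Ros (\cite{MPR21}) extended this to finite genus and countably many ends, allowing compact boundary. The {\it embedded Calabi-Yau conjecture} of Mart\'{\i}n, Meeks, Nadirashvili, P\'erez and Ros predicts that an open connected surface has a complete bounded minimal embedding exactly when each of its ends has infinite genus (see \cite{FMM12}, and \cite{MPR21} for a variant). In the direction of existence, the literature contains complete embedded examples of unbounded curvature in $\R^3$ (\cite{Tra12}), nonproper ones in $\mathbb{H}^3$ (\cite{Cos11}), and recently nonproper hypersurfaces in $\R^{n+1}$, $n\geq3$ (\cite{AM26}). Our main result realizes every topological type that the conjecture allows:

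\begin{theorem}\label{main}
Every open connected surface whose ends all have infinite genus admits a complete bounded minimal embedding in $\R^3$.
\end{theorem}

Thus the space of ends can be any nonempty closed subset of the Cantor set. The surface can also be one-sided, which is impossible for a surface properly embedded in $\R^3$.

If there are countably many ends and one has finite genus, then some end is an annulus. A complete embedded minimal annulus with compact boundary is proper (\cite{CM08}, \cite[\S3]{MPR21}). So the conjecture holds in full in this case:

\begin{cor}
An open connected surface with countably many ends admits a complete bounded minimal embedding in $\R^3$ if and only if all its ends have infinite genus.
\end{cor}

We do not prove the necessity for uncountably many ends, nor the variants of the conjecture which ask for properness in a prescribed domain. Our surfaces accumulate on very small sets, and this gives an embedded version of the theorem of Mart\'{\i}n-Nadirashvili (\cite{MN07}):

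\begin{theorem}\label{jordan}
Let $M\subset\R^3$ be a compact embedded minimal surface and let $\epsilon>0$. There is a complete embedded minimal surface $\Sigma$ within Hausdorff distance $\epsilon$ of $M$, such that $\overline\Sigma\setminus\Sigma$ consists of disjoint Jordan curves of Hausdorff dimension one, one uniformly $\epsilon$-close to each component of $\partial M$.
\end{theorem}

Every smooth Jordan curve bounds a compact embedded minimal surface (\cite{HS79}). Hence the Jordan curves which bound complete embedded minimal surfaces are dense.

\subsection*{Outline of the construction}
Our construction loosely resembles that of Huang-Wang (\cite{HW15}), where many small catenoids, placed independently of one another, can hold a minimal surface in a prescribed shape made of bands and disks joined by narrow bridges. Their catenoids are barriers and their surfaces are stable. Complete stable minimal surfaces in $\R^3$ are flat, so we make the catenoids part of the surface instead.

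A row of catenoidal necks bends a sheet along a curve, and each neck opens into a new sheet. We bend the new sheets in turn, so that all of them climb very slowly through the parallel surfaces of a mean convex {\it scroll}, which is a long strip rolled up in a thin tube around the boundary. The gain in length is Nadirashvili's Pythagorean effect, and the scroll confines it to the tube. We then remove the self-intersections, adjust the topology with narrow bridges, and repeat along an exhaustion as in \cite{FMM12}.

Kapouleas (\cite{Kap11}) suggested desingularization for this problem and pointed out that triple points stand in the way. We avoid them by adding one embedded sheet at a time. This is possible because each neck can be cut in two places, one of which misses all earlier sheets.

\subsection*{Plan of the paper}
Section \S2 collects facts on perturbations, spinors and Scherk surfaces. In \S3.1 we build rows of catenoids, in \S3.2 we remove double curves, and in \S3.3 we construct the scroll. Both theorems are proved in \S3.4. Most notation is local to its subsection.

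\section{Preliminaries}

\subsection{Perturbations}
Whenever we approximate a compact minimal surface, we allow an arbitrarily thin collar of its boundary to be removed. We write $\nu$, $A$, $H$ and $L$ for the unit normal, second fundamental form, mean curvature and Jacobi operator. On a one-sided surface, normal variations are sections of the normal bundle.

\begin{lem}\label{generic}
A compact minimal surface can be approximated by one which has no nonzero Jacobi field vanishing on the boundary, and which is in general position with respect to itself and to finitely many given curves and surfaces.
\end{lem}

\begin{proof}
Removing a thin collar increases the Dirichlet eigenvalues strictly and slightly. This gives the first property, in any ambient metric. By the implicit function theorem, every finite dimensional space of Jacobi fields is then tangent to a family of minimal immersions.

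Jacobi fields take arbitrary values at distinct interior points. Otherwise a nontrivial combination of Green's functions would have zero Cauchy data on the boundary, contrary to unique continuation. The sets of pairs, triples and quadruples of distinct points with a common image are compact. So Sard's theorem, applied to one such family, gives general position.
\end{proof}

\subsection{Spinors and narrow bridges}
For $s\in\C^2$ let
\[
\pi(s)=\bigl(s_1^2-s_2^2,\ i(s_1^2+s_2^2),\ 2s_1s_2\bigr),
\]
and let $B$ be the symmetric bilinear map with $B(s,s)=\pi(s)$. In a conformal coordinate $w$, a minimal immersion satisfies $df=\re\pi(s)\,dw$ with $s$ holomorphic and nowhere zero (see \cite{KS96}). A holomorphic change of coordinate multiplies $s$ by a square root of its derivative, and $w\mapsto\bar w$ replaces $s$ by $\pm i(\bar s_2,-\bar s_1)$. We fix the signs so that $s$ is a global section of a real vector bundle of rank four, whose sections we call {\it spinors}. Every nowhere zero holomorphic spinor with vanishing real periods defines a minimal immersion.

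A compact set is {\it Runge} if its complement has no relatively compact component. The theorems of Cousin, Runge and Mergelyan hold for spinors: apply them on the orientation cover and average. We also note that
\begin{equation}\label{onto}
h\mapsto\re B(s,h)\ \text{ maps $\C^2$ onto $\R^3$, with a right inverse of norm }\leq C/|s|.
\end{equation}
By symmetry it suffices to check this for $s=(1,0)$, where $B(s,h)=(h_1,ih_1,h_2)$. By \eqref{onto} and Mergelyan's theorem, global holomorphic variations of $s$ change the periods along a Runge graph arbitrarily to first order. The next lemma is a form of the approximation theorem of \cite{AFL20}.

\begin{lem}\label{bridge}
Let $M$ be a compact embedded minimal surface. Let $c$ be an embedded arc which leaves $\partial M$ in the conormal direction at both endpoints and is otherwise disjoint from $M$. Then $M\cup c$ is approximated by embedded minimal surfaces consisting of $M$ and a narrow band along $c$. The band may be attached in either of the two topologically distinct ways.
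\end{lem}

\begin{proof}
Attach an abstract band and extend the conformal structure. Extend $df$ continuously along the core of the band, as a conformal linear map whose tangential part is the velocity of $c$. Approximate the resulting spinor uniformly on $M\cup c$ by holomorphic ones, and correct the small periods along a spine by the inverse function theorem. The new immersion is $C^1$-close to the inclusion on $M\cup c$. So it is injective there, and it embeds a neighborhood.
\end{proof}

\subsection{Scherk surfaces}
For $0<\theta<\pi/2$, the Scherk surface is the embedded minimal surface
\begin{equation}\label{scherk}
F(x):=\cos^2\theta\cosh\frac{x_1}{\cos\theta}-\sin^2\theta\cosh\frac{x_2}{\sin\theta}-\cos x_3=0,
\qquad \nu=\frac{\nabla F}{|\nabla F|}.
\end{equation}
It is invariant under the translation $T$ by $2\pi e_3$ and under the three coordinate reflections. Its four wings converge exponentially to vertical half-planes. The Gauss map identifies its quotient by $T$ conformally with the sphere minus four points of the equator. Let $r$ be the horizontal distance along the wings. A function is {\it exponentially small} if, for some $\kappa>0$, it and each of its derivatives are $O(e^{-\kappa r})$.

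Under $x\mapsto-x$ the ambient tensor $A$ is even and $\nu$ is odd. Using the reflections as well, we have over one period
\begin{equation}\label{parity}
\int A_{ij}\nu_k=0,\qquad \int\nu_1\nu_3=\int\nu_2\nu_3=0 .
\end{equation}

\begin{lem}\label{periodic}
Let $q$ be periodic and exponentially small, with $\int q\nu_3=0$. Then $Lw=q$ has a periodic solution which, on each wing, is affine in $r$ up to an exponentially small term. If also $\int q\nu_1=\int q\nu_2=0$, then $w$ can be taken bounded. The solution can be chosen to depend smoothly on parameters.
\end{lem}

\begin{proof}
Let $\chi_j$ be a cutoff function of the $j$-th wing. By Green's formula, $\int L(\chi_jr)\nu$ is $2\pi$ times the limiting normal of that wing. These normals span the horizontal plane, so we reduce to the second case. There the equation becomes $(\Delta+2)w=\tilde q$ on the sphere, with $\tilde q\in L^p$ for some $p>1$ and orthogonal to the kernel. The solution is H\"older continuous, so it converges exponentially on the wings. Smooth dependence holds because $L$, acting on a weighted H\"older space extended by the $\chi_j$, is a Fredholm family with kernel of constant dimension.
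\end{proof}

The proof of the next lemma uses the function which Montiel-Ros (\cite{MR91}) associate with a Jacobi field.

\begin{lem}\label{liouville}
Let $u$ be a Jacobi field on a Scherk surface such that
\[
|u|\leq C(1+|x|)^{1/2}+C|x_3|e^{-\kappa r}.
\]
Then $u=c\ip x\nu+\ip b\nu$ with $c\in\R$ and $b\in\R^3$. The upward flux $\int(\nu_3\partial_nu-u\partial_n\nu_3)$ through a cross-section equals $c$ times a negative constant.
\end{lem}

\begin{proof}
We first show that, for $0<\xi<1$, a complex Jacobi field $v$ with $v\circ T=e^{2\pi i\xi}v$ which is square integrable over a period must vanish. We may assume that $v$ is even or odd in each of $x_1$ and $x_2$. If it is odd in $x_i$, then $v/\nu_i$ is smooth and $\operatorname{div}(\nu_i^2\nabla(v/\nu_i))=0$. Integration by parts shows that $v/\nu_i$ is constant, hence zero.

Suppose $v$ is even in both variables. The quarter $\{x_1,x_2\geq0\}$ is the universal cover of a spherical lune punctured on the equator. We identify it conformally with $\{\rho+i\tau:\rho\geq0\}$, so that the sides of the lune have midpoints $\tau=0,\pi$ modulo $2\pi$. In the spherical metric $\Delta v=-2v$, and Bochner's formula shows that
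\[
\psi=\ip{\nabla v}{\nabla\nu_3}+v\nu_3
\]
is harmonic. It satisfies the Neumann condition and is $O(e^\rho)$. So, with $\eta=1-\xi$ and after possibly exchanging $\xi$ and $\eta$,
\[
\psi=a\cosh(\xi\rho)e^{i\xi\tau}+b\cosh(\eta\rho)e^{-i\eta\tau}.
\]
On a meridian with latitude $\phi$ we have $\psi=v'\cos\phi+v\sin\phi$. By evenness $dv=0$ at the poles. Hence along each side
\[
\int\tan\phi\,d\psi=\int(v''+v)\sin\phi\,d\phi=0 .
\]
The weight $\tan\phi$ is odd about the midpoint and has one sign on each half, and each half has $\tau$-length less than $\pi$. The two sides therefore give $aI_1+bI_2=0$ and $aI_3-bI_4=0$ with all $I_k>0$. Thus $\psi=0$, so near a pole $v$ is a multiple of $\cos\phi$ on each meridian. Since $dv=0$ at the pole, $v=0$.

On functions with multiplier $e^{2\pi i\xi}\neq1$, the operator $L$ is self-adjoint and Fredholm, so it is invertible. The inverse is smooth in $\xi$ and preserves exponential decay at a small rate. For compactly supported smooth $q$ and for $\chi\in C_c^\infty(0,1)$, the function
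\[
\int\chi(\xi)\,L^{-1}\Bigl(\sum_ne^{-2\pi in\xi}q\circ T^n\Bigr)d\xi
\]
decreases rapidly, so its image under $L$ is orthogonal to $u$. Therefore the sequence $\int u\,(q\circ T^n)$ has Fourier transform supported at $0$. It grows at most linearly, so it is affine in $n$.

It follows that $u\circ T-u$ is periodic and $O(e^{-\kappa r})$. A periodic Jacobi field which is $o(r)$ extends to the sphere, so it has the form $\ip b\nu$. Hence $u\circ T-u=2\pi c\,\nu_3$, and the same remark applies to $u-c\ip x\nu$.

The flux is independent of the section. On $\{x_3=0\}$ or $\{x_3=\pi\}$ it equals $-\int u\cos x_3/|\nabla F|$, which vanishes for $u=\nu_i$. If $\theta\geq\pi/4$, then \eqref{scherk} gives $|x_1|/\cos\theta>|x_2|/\sin\theta$ on $\{x_3=0\}$, and so $\ip x{\nabla F}>0$ there. If $\theta\leq\pi/4$, then in the same way $\ip x{\nabla F}<0$ on $\{x_3=\pi\}$.
\end{proof}

\section{Main Construction}

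This section develops two operations on minimal surfaces: bending along a curve (Theorem~\ref{crease}) and removing a double curve (Theorem~\ref{desing}). We combine them in Theorem~\ref{key}, which is then iterated.

\subsection{A row of catenoids along a crease}
An {\it Enneper disk} centered at $p$ is an embedded compact disk around $y=0$ in a surface $p+\re\int_0^y\pi(c_0+c_1y)\,dy$, where $c_0\neq0$ and $c_1$ is Hermitian orthogonal to $c_0$. Its tangent plane and its traceless second fundamental form at $p$ can be prescribed freely.

Let $M$ be a compact immersed minimal surface with at least two boundary components, one of which is an analytic Jordan curve $\beta$. Let $M'$ be a minimal annulus with $\beta$ as a boundary component. Suppose that their inward conormals $\eta,\eta'$ make an angle $\pi-a(p)$ at $p\in\beta$, with $a>0$, and put $n=-(\eta+\eta')/|\eta+\eta'|$. Let $E_p$ be a smooth family of Enneper disks centered at $p\in\beta$, with normal $n(p)$, such that
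\begin{equation}\label{clear}
\begin{gathered}
E_p\cap\beta=\{p\},\ \text{ and the points $q\in\beta$ near $p$ lie}\\
\text{on the side $-n$ of $E_p$, at distance at least $c|q-p|^2$ from it.}
\end{gathered}
\end{equation}

\begin{theorem}\label{crease}
There is an absolute constant $a_0>0$ such that, if $a<a_0$, then for large $N$ there is a minimal immersion of $M\cup_\beta M'$ minus $N$ disks, with necks near $N$ equally spaced points $p_k\in\beta$. Each neck carries two {\em cut circles}. Cutting every neck along either of them leaves a main part and $N$ annuli, called {\em flaps}, and the following hold.
\begin{enumerate}
\item The main part is embedded near $\beta$. As $N\to\infty$ it converges to $M\cup M'$, uniformly, and smoothly away from $\beta$.
\item The $k$-th flap is embedded. It approaches $E_{p_k}$, smoothly away from $p_k$ and uniformly in $k$.
\item The cut circles of each neck miss all the other flaps.
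\item Fix a smooth surface whose normal line, at its points on $\beta$, is within angle $1/10$ of $n$. For large $N$ it misses at least one cut circle of each neck.
\end{enumerate}
\end{theorem}

\begin{proof}
Rescale so that $\beta$ has length $2\pi$. Both surfaces continue analytically across $\beta$. Arclength extends to a conformal coordinate $w=u+iv$ which welds them, with $M=\{v\leq0\}$ near $\beta$. Let $s_+$ and $s_-$ be the spinors of $M$ and $M'$, with signs chosen so that they are close on $\beta$, and put $d=s_+-s_-$ and $m=(s_++s_-)/2$. On $\beta$ we have $|s_\pm|=1$ and $\pi(s_+)-\pi(s_-)=i(\eta+\eta')$. In an orthonormal frame with $e_1=\beta'$ and $e_3=n$ this gives
\begin{equation}\label{frame}
\begin{gathered}
-2iB(d,m)=\eta+\eta'=-2\sin(a/2)\,e_3,\\
\pi(m)=\cos^2(a/4)(e_1-ie_2),\qquad \pi(d)=4\sin^2(a/4)(e_1+ie_2).
\end{gathered}
\end{equation}

\step{1} We replace the jump $d$ by a row of poles. Let $K_0(w)$ be $\frac12\cot\frac w2$ or $\frac12\csc\frac w2$, according as $s_\pm$ are periodic or antiperiodic. A collar of $\beta$ is Runge, because there is boundary on both sides of it. By the theorems of Cousin and Runge, for $\xi\in\beta$ and $c\in\C^2$ there is a meromorphic spinor $K_\xi[c]$ whose only pole is $\xi$, and which differs from $K_0(w-\xi)c$ by at most $|c|$ on the collar. We take it real linear in $c$ and, by a partition of unity, smooth in $\xi$.

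The spinor $h_0=s_\pm-\int_\beta K_\xi[d/2\pi i]\,d\xi$ has no jump, so it is holomorphic. Write $E_p$ with $c_0=d(p)$ and $c_1=ie(p)$. With $w_k=2\pi k/N$ we set
\begin{equation}\label{ansatz}
s=h_0+h+\frac1N\sum_kK_{w_k}\bigl[-i(d(w_k)+b_k)\bigr]+\frac1{N^3}\sum_k(\partial_\xi K)_{w_k}[e(w_k)].
\end{equation}
The unknowns are a holomorphic spinor $h$ and vectors $b_k\in\C^2$. We use the norm $\|b\|^2=N^{-1}\sum|b_k|^2$.

Suppose that $b=0$ and $h=0$. Then $s=s_\pm+O(1/N)$ away from $\beta$. In the collar, the residue theorem shows that $s$ without its last sum equals $m-\frac i2d\cot\frac{Nw}2+O(1/N)$.

\step{2} We solve the period problem. Apart from loops around the poles, the real homology has a basis consisting of a curve in $M$ parallel to $\beta$ and the cycles of a graph $G\subset M$ disjoint from the collar. We choose $G$ so that its union with the collar is Runge.

By \eqref{onto} and Mergelyan's theorem, the linearized period map has a right inverse $P=(P_\beta,P_G)\mapsto h(P)$ with $|h(P)|\leq C|P_\beta|+\epsilon|P_G|$ on $\beta$. Here $C$ is absolute and $\epsilon$ is as small as we like. Let $P(b)$ be the linearized periods, at $s_+$, of the terms of \eqref{ansatz} that contain $b$. The Cauchy transform of $s_+$ is bounded in $L^2(\beta)$, so $|P_\beta(b)|\leq C\|b\|$ for large $N$. Also $|P_G(b)|\leq C'\|b\|$, with $C'$ independent of $N$. We take $\epsilon\leq1/C'$ and $h=h(\tau-P(b))$, where $\tau$ is a new unknown.

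Let $m_k$ and $m_k'$ be the value and the derivative of the regular part of $s$ at $w_k$. Then
\[
N\operatorname{Res}_{w_k}\pi(s)\,dw=-2iB(d(w_k)+b_k,m_k)+2N^{-2}B(e(w_k),m_k').
\]
We need these vectors to be real, and the other real periods to vanish. This is a quadratic system in $(b,\tau)$. At the origin $m_k=m(w_k)+O(1/N)$ and $m_k'=O(N)$, so its constant term is $O(1/N)$ by \eqref{frame}.

Up to $O(1/N)$, the linear term is $\tau$ for the periods, and
\[
-2\re B(b_k,m(w_k))-2\re B(d(w_k),(\mathcal Hb)_k)+O(|\tau|)
\]
for the residues. The operator $\mathcal H$ is a discrete Hilbert transform plus the bounded terms estimated above, so its norm is at most an absolute constant. Since $|d|\leq a_0$, it follows from \eqref{onto} that for small $a_0$ the linear term has a right inverse bounded independently of $N$.

The quadratic term has norm $O(\sqrt N)$. The contraction principle therefore gives a solution with $\|b\|+|\tau|=O(1/N)$. With $z=N(w-w_k)$ and $|\re z|\leq\pi$, the Cauchy-Schwarz inequality yields
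\begin{equation}\label{expansion}
s=m-\frac i2d\cot\frac z2+\frac{e(w_k)}{Nz^2}+O\bigl(N^{-1/2}(1+|z|^{-1})\bigr).
\end{equation}

\step{3} We read off the geometry. In the variable $y=1/(Nz)$, the form $\pi(s)\,dw$ tends to $\pi(d+iey)\,dy$, which describes $E_{p_k}$. We cut the surface off at the boundary of this disk. On the remaining part $s\neq0$, because $m$ and $e$ are orthogonal to $d$. In the variable $z$, the surface dilated by $N$ tends to the periodic model
\[
x_1+ix_2=\cos^2(a/4)\,z+\sin^2(a/4)\,\overline{\bigl(z+2\cot(z/2)\bigr)},\qquad
x_3=-2\sin(a/2)\log|\sin(z/2)| .
\]

Fix a large absolute constant $R$ and then take $a_0$ small. On $a/R\leq|z|\leq Ra$ the model is close to a catenoid of neck size $a$, with waist $|z|=a/2$. Inside this annulus it is a graph lying higher. Outside the disks $|z-2\pi j|\leq Ra$ it lies lower, and its horizontal projection has differential close to the identity.

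We take $|z|=\frac a2\exp(\pm1)$ as the cut circles. They have radius less than $2a$ and heights about $2a$ apart, which gives (4). The description of the model gives (2), and it gives (3) for necks a bounded number of steps apart. Outside the disks $|z|\leq Ra$, the differential of the immersion near $\beta$ is close to that of $M$ by \eqref{expansion}. Hence two points of the main part near $\beta$ with the same image are within $O(1/N)$ of a common neck, where the model applies. This proves (1).

It remains to compare the $k$-th flap with the $j$-th neck when $x=|p_j-p_k|\gg1/N$. If $x$ is bounded below, we use the first part of \eqref{clear}. If $x$ is small, we integrate \eqref{expansion} along $v=-1/N$ and along the flap. The flap then lies above the neck by at least
\[
cx^2+cN^{-1}\log(Nx)-CN^{-1/2}x-CN^{-1}\ \geq\ N^{-1}\bigl(c\log(Nx)-C''\bigr)>0 .
\]
This proves (3).
\end{proof}

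\subsection{Removing double curves}
Desingularization by Scherk surfaces was carried out with symmetry in \cite{Kap97}. A general theorem for closed double curves is announced and outlined in \cite{Kap11}. We need arcs as well, and we include a proof. It uses the averaged Lagrangian method of Whitham (\cite{Whi65}).

\begin{theorem}\label{desing}
Let $f:M\to\R^3$ be a compact minimal surface which extends across its boundary. Let $\gamma$ be a compact embedded one-manifold along which two sheets of $f$ cross transversally. Assume that
\begin{enumerate}
\item the four half-sheets are not permuted along any closed component;
\item the arcs end transversally on the boundary of both sheets, and can be completed to disjoint closed curves by arcs otherwise disjoint from $f(M)$.
\end{enumerate}
Then there is a minimal surface in which the two sheets near $\gamma$ are replaced by one embedded surface. The new part lies in any given neighborhood of $\gamma$, and the rest is as smoothly close to $f$ as we like.
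\end{theorem}

We first reduce to closed curves. Continue the two sheets as crossing strips along the completing arcs, without permuting the half-sheets. Choose coordinates $(s,x,y)$ in which the strips are $\{y=0\}$ and $\{x=0\}$. A conformal change of the ambient metric makes both mean curvatures vanish along $x=y=0$. Now add
\[
xy\bigl(\alpha_1(s,x)\,dx^2+\alpha_2(s,y)\,dy^2\bigr)
\]
to the metric. This changes the two mean curvatures by nowhere zero multiples of $x\alpha_1$ and $y\alpha_2$, so we can make narrow strips minimal. The metric is unchanged near $f(M)$.

We may thus assume that $\gamma$ is closed and that $\R^3$ carries a Riemannian metric. By Lemma~\ref{generic}, we may also assume that the Jacobi operator $J$ of $f$ has no Dirichlet kernel. We write the argument for one component of $\gamma$. Several components are treated simultaneously, with one phase $\sigma$ for each.

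Let $Q$ be a fixed sphere with four cylindrical ends, with coordinates $(r,z)$ and cutoff functions $\chi_j$. We parametrize the quotients of all Scherk surfaces by $Q$, smoothly in the angle and in the period $2\pi\lambda$. Here $z:Q\to\R/2\pi\Z$ is a fixed map such that $x_3-\lambda z$ is periodic and vanishes on the ends. Let $M^\circ$ be $M$ cut along $\gamma$. On the four half-sheets we use Fermi coordinates $(s,t)$, where $s$ is arclength on $\gamma$ and $0\leq t\leq2t_0$.

A {\it two-scale function} consists of a smooth outer part $F^o$ on $[0,\e_0]\times M^\circ$ and a smooth inner part $F^i$ on $[0,\e_0]\times\gamma\times Q$. The inner part is exponentially small and vanishes for $\e r\geq t_0$. The value of the function is
\[
F=F^i+\sum_j\chi_jF^o_j(\e,s,\e r)
\]
in the tube $\{\e r\leq2t_0\}$, and $F^o$ elsewhere. This class is closed under smooth nonlinear operations and under differentiation along $\gamma\times Q$.

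We consider maps $Y=f+\e U$, where $U$ is two-scale and vanishes on $\partial M$, and functions $\mu(\e,s)=1/\lambda>0$ with $\oint\mu\,ds=2\pi$. Let $\partial_s\varphi=\mu$ and $\e=1/N$. For each phase $\sigma\in\R/2\pi\Z$, the restriction of $Y$ to $\{z=N\varphi(s)+\sigma\}$ is a compact surface $\Sigma_\sigma$. Its differential divided by $\e$ is the two-scale form
\[
DY=\e^{-1}d_QY+\lambda\,\partial_sY\,dz .
\]
We require that $DY=dX_s$ at $\e=0$. Here $X_s$ is the Scherk surface with axis $\gamma'(s)$ and period $2\pi\lambda(0,s)$ whose wings are parallel to the half-sheets. Such a $U$ exists for any $\lambda$, since the wings converge exponentially to half-planes.

For small $\e$ the part of $\Sigma_\sigma$ in the tube is embedded, and so are normal graphs over it of size $o(\e)$ and small gradient. Indeed, at distance $O(\e)$ from $\gamma$ it is close to a Scherk surface, and further out it consists of four disjoint graphs.

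The functions $h=\e H$ and $Z=\lambda\ip{\partial_sY}\nu$ are two-scale. The outer part of $Z$ is zero, and $Z=\lambda\nu_3$ at $\e=0$. The normal velocity of $\Sigma_\sigma$ with respect to $\sigma$ is $-\e Z$. Hence $h=O(\e^K)$ implies $LZ=O(\e^{K-2})$. The following two lemmas are proved after the theorem.

\begin{lem}\label{formal}
For every $K$ we can choose $Y$ and $\mu$ so that $h=O(\e^K)$.
\end{lem}

\begin{lem}\label{linear}
Let $K\geq10$ and let $\e$ be small. If $u$ vanishes on $\partial\Sigma_\sigma$ and $\int uZ=0$, then $\sup|u|\leq C\e^{-1/2}\sup|Lu|$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{desing}]
Consider $(u,c)\mapsto Lu-cZ$, with $u$ as in Lemma~\ref{linear}. This operator has index zero. Pairing with $Z$ estimates $c$. By the lemma and Schauder estimates at scale $\e$, the operator has an inverse of norm $O(\e^{-p})$ in H\"older spaces. The quadratic remainder of the mean curvature and the $\sigma$-derivatives of these operators obey such bounds too, with $p$ independent of $K$.

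For large $K$, the contraction principle gives $u_\sigma$ whose normal graph has mean curvature $c(\sigma)Z$. Both $u_\sigma$ and $\partial_\sigma u_\sigma$ are $O(\e^{10})$ in $C^2$. The area of the graph is periodic in $\sigma$, with derivative
\[
\e c\int Z^2+O(\e^5|c|).
\]
Since $\int Z^2$ is comparable to $\e$, we have $c=0$ at a critical point of the area.
\end{proof}

\begin{proof}[Proof of Lemma \ref{formal}]
Let $da$ and $\nabla z$ be the area element and the gradient defined by $DY$, and put
\[
\Phi(\e,s)=\int_Q\bigl(1-\lambda\ip{\nabla z}{\partial_sY}\bigr)\,da .
\]
The integrand has zero outer part, so $\Phi$ is smooth.

The integral $\iint\mu\,da\,ds$ over the tube is a constant multiple of the area averaged over $\sigma$. Its variation in $\mu$ is $\oint\Phi\,\delta\mu\,ds$, and its variation in $Y$ is $-\e^{-1}\iint\mu h\ip{\delta Y}\nu\,da\,ds$. It is invariant under reparametrizations of $s$, for which $\delta Y=\psi\,\partial_sY$ and $\delta\mu=(\psi\mu)'$. These are tangent to the boundary of the tube, so
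\begin{equation}\label{noether}
\int_Qh\ip{\partial_sY}\nu\,da=-\e\,\partial_s\Phi .
\end{equation}
Since $x_3$ is harmonic on $X_s$, we have $\Phi(0,s)=\int\nu_3^2\,da$. This is $\lambda^2$ times a positive function of the angle. We choose $\lambda_0=\lambda(0,\cdot)$ so that it is a constant $\Phi_0$.

We prove by induction that we can arrange $h^i=O(\e^k)$ and $h^o=O(\e^{k+1})$. This holds for $k=1$, because $f$ and $X_s$ are minimal. Assume it for $k$, and let $h_k$ be the coefficient of $\e^k$ in $h^i$. We shall use that a change of $X_s$ by $\e^l\dot X$, with $l\geq1$, changes $h$ by $\e^lL\ip{\dot X}\nu$ to leading order. A change of $Y^o$ by $\e^lV$ changes $h^o$ by $\e^{l+1}J\ip V\nu$ to leading order.

(a) We arrange that $\int h_k\nu_3=0$. By \eqref{noether}, this means that the coefficient $\Phi_{k-1}$ of $\e^{k-1}$ in $\Phi$ is constant, which holds if $k=1$. For $k\geq2$ we add $\e^{k-1}\dot\mu$ to $\mu$, and add to $U$ the corresponding infinitesimal dilation of $X_s$. Dilation gives a Jacobi field, so the induction hypothesis is preserved. The coefficient $\Phi_{k-1}$ changes by $-2\Phi_0\lambda_0\dot\mu$. We can make it constant with $\oint\dot\mu\,ds=0$.

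(b) We solve $Lw=-h_k$ by Lemma~\ref{periodic} and add $\e^{k+1}w\nu$ to $Y$. Its linear growth contributes $\e^kt$ times a function of $s$ to the outer part, and we cut this off away from $\gamma$. Now $h^i=O(\e^{k+1})$ and $h^o=\e^{k+1}q+O(\e^{k+2})$, with $q$ smooth on $M^\circ$.

(c) We solve $Jv=-q$ on $M$ with $v=0$ on $\partial M$. Solving formally in $t$ on each half-sheet shows that $v$ is the sum of a smooth function on $M$ and a smooth function on $M^\circ$ which is $O(t^2)$. Near $\gamma$, the first summand is the normal component, on both sheets, of a single ambient vector field $V$.

We add $\e^kV(Y)$ to $Y$, cut off away from $\gamma$. We add the rest of $\e^kv\nu$, which is $O(\e^kt^2)$, to the outer part. Then $h^o=O(\e^{k+2})$. On the Scherk scale, the only effect of order $\e^k$ is that of a constant change of the ambient metric. So the new coefficient $h_k$ is a linear combination of the $A_{ij}$. By \eqref{parity} we can repeat (b) with $w$ bounded, and this changes $h^o$ by only $O(\e^{k+2})$. The induction is complete.
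\end{proof}

\begin{proof}[Proof of Lemma \ref{linear}]
Divide the part of $\Sigma_\sigma$ in the tube into its $N$ periods $C_i$, lying near points $x_i\in\gamma$. Put $a_i=\int_{C_i}uZ/\int_{C_i}Z^2$. Let $w=u-a_iZ$ on $C_i$, and $w=u$ elsewhere. Let $\Sigma(x,\rho)$ be the part of the tube within distance $\rho$ of $x\in\gamma$, and fix a large $R$. Define $\|u\|$ as the least $\Lambda$ such that, for all $i$, all $x$ and all $R\e\leq\rho\leq t_0$,
\begin{equation}\label{norm}
|w|\leq\Lambda,\qquad |a_{i+1}-a_i|\leq\Lambda\sqrt\e,\qquad
\inf_{b\perp\gamma'(x)}\ \sup_{\Sigma(x,\rho)}|w-\ip b\nu|\leq\Lambda\sqrt\rho .
\end{equation}
Since $\int uZ=0$, we have $|a_i|\leq C\|u\|/\sqrt\e$. So it suffices to prove that $\|u\|\leq C\sup|Lu|$.

Suppose instead that $\|u\|=1$ and $\sup|Lu|\to0$ along a sequence $\e\to0$. We show that \eqref{norm} then holds with $\Lambda=o(1)$. The minimizers $b(x,\rho)$ in \eqref{norm} are bounded. Moreover $b_j=b(x_j,R\e)$ differs from $b(x,\rho)$ by $O(\sqrt\rho)$ when $|x_j-x|=O(\rho)$. On a period, a two-scale function differs from its value on the frozen Scherk surface by $O(\e(1+r))$, and for inner parts this error also decays exponentially.

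\vskip 0.05in
{\it The scale $\e$.} Take any sequence of indices $i$ and dilate by $1/\e$ about $x_i$. We have $L\ip{b_i}\nu=O(1/\e)$. So $\e^{-1/2}(u-a_iZ-\ip{b_i}\nu)$ subconverges to a Jacobi field with the growth of Lemma~\ref{liouville}, say $c\ip x\nu+\ip b\nu$. By \eqref{parity}, $\ip{b_i}\nu$ contributes only $O(\e)$ to $a_i$ and $a_{i+1}$. Hence $\e^{-1/2}(a_{i+1}-a_i)\to2\pi c$.

Let $\omega_i$ be the flux of $Z\nabla u-u\nabla Z$ across the tube at $C_i$. By Green's formula, all the $\omega_i$ agree up to $O(\e)$. By Lemma~\ref{liouville}, $\ip{b_i}\nu$ contributes $O(\e)$ to $\omega_i$, and $\e^{-1/2}\omega_i$ tends to a negative multiple of $c$. The indices were arbitrary, so
\[
a_{i+1}-a_i=-k_i\omega_0+o(\sqrt\e)
\]
uniformly in $i$, where the $k_i$ lie between two positive constants. Summing around $\gamma$ gives $\omega_0=o(\sqrt\e)$. Thus $c=0$ in every such limit. This improves the second inequality of \eqref{norm}. It also improves the third for $\rho=O(\e)$, since the definition of $w$ removes the component $b_3\nu_3$.

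\vskip 0.05in
{\it Larger scales.} Let $\rho/\e\to\infty$. If $\rho\to0$ put $b=b(x_i,\rho)$, and if $\rho$ is fixed put $b=0$. Let $u'=u-a_iZ-\ip b\nu$. Let $V$ be a vector field supported within $O(\rho)$ of $x_i$, with $|\nabla^kV|\leq C\rho^{-k}$. On the part of the surface in the tube,
\[
L\ip V\nu=-2\ip A{\nabla V}+O(\rho^{-2}),\qquad
\int u'L\ip V\nu=\int\ip V\nu Lu'=o(\sqrt\rho).
\]
We claim that the region $\{t\leq\delta\rho\}$ contributes $O(\delta\sqrt\rho)+o(\sqrt\rho)$ to the first integral.

We have $|u'|\leq C\sqrt\rho+C\rho\e^{-1/2}e^{-\kappa r}$. So the terms of size $O(\rho^{-2})$, which include the outer part of $A$, contribute $O(\delta\sqrt\rho+\sqrt\e)$. For the inner part of $A$ we may integrate over whole periods. On $C_j$ we have
\[
u'=\ip{B_j}\nu+O(\sqrt\e(1+r)),\qquad B_j\in\R^3,\quad |B_j|\leq C\rho/\sqrt\e .
\]
When the surface and $\nabla V$ are frozen, the integral of $\ip{B_j}\nu\ip A{\nabla V}$ vanishes by \eqref{parity}. Hence $C_j$ contributes at most $C(\e/\rho)(\sqrt\e+|B_j|\e/\rho)$. The sum over $O(\rho/\e)$ periods is $O(\sqrt\e)$, and the claim follows.

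Suppose that $\rho\to0$, and dilate by $1/\rho$. Away from the axis, $\rho^{-1/2}u'\nu$ subconverges to a normal field on two crossing planes, which grows at most like the square root of the distance. By the third inequality of \eqref{norm} at the scales $\delta\rho$, it is continuous across the axis on each plane. By the claim it is weakly harmonic on each plane. So it is the normal part of a constant vector $b'$ orthogonal to the axis. Such a vector is determined by its two normal components. The same inequality therefore shows that $\rho^{-1/2}(w-\ip b\nu)-\ip{b'}\nu\to0$ uniformly on $\Sigma(x_i,\rho)$, including near the axis.

For fixed $\rho$, the same argument shows that $w$ subconverges to a Jacobi field on the uncut surface $M$ which vanishes on $\partial M$. This field is zero, and $\sup|w|\to0$. All of \eqref{norm} now holds with $\Lambda=o(1)$, a contradiction.
\end{proof}

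\subsection{The scroll}
We now move a boundary curve far away in the intrinsic metric, without leaving a thin tube around it.

\begin{theorem}\label{key}
Let $M$ be a compact embedded minimal surface with at least two boundary components, and let $U$ be a neighborhood of one of them. There is a compact embedded minimal surface, obtained from an arbitrarily small perturbation of $M$ by replacing a thin collar of this component with a connected orientable surface $F\subset U$, such that every path in $F$ from the attaching curve to the rest of $\partial F$ has length greater than $1$.
\end{theorem}

\begin{proof}
The proof has five steps. The constants $a,\ell,\eta,\delta,h$ are chosen in this order.

\step{1} We define the scroll. Fix a small absolute constant $a<a_0/2$. Let $\Gamma:\R\to\R^2$ be an injective unit speed curve with $\Gamma(0)=0$, whose curvature lies between two positive constants. We require that $\Gamma$ is an arc of a unit circle on $[-3a/2,3a/2]$, and that its two tails spiral inward within distance $a^2/4$ of the endpoints of this arc. Consider the ray from $0$ through the point of the circle with parameter $-2a$. It makes the angle $a$ with $\Gamma$, passes underneath one spiral, and meets $\Gamma$ only at $0$.

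Let $\ell$ be large, depending only on $\Gamma$. Cut $M$ along an analytic curve $\beta\subset U$ which is parallel to the given boundary component and oscillates enough to have length greater than $\ell$. Identify the normal planes of $\beta$ with $\R^2$ so that the ray is tangent to $M$. With $u$ the arclength on $\beta$, the scroll is
\[
S=\{\beta(u)+\eta\,\Gamma(v/\eta):\ |v|\leq\ell\}.
\]
For small $\eta$ it is an embedded annulus in $U$ which meets $M$ only along $\beta$. Its metric is close to $du^2+dv^2$, and $\eta H$ is close to the curvature of $\Gamma$. Let $t$ be the signed distance from $S$, positive on the convex side. We describe surfaces as graphs of $t$ in the coordinates $y=(u,\sqrt3\,v)$.

Through a point $(y_0,t_0)$, with any small slope vector $g$, there passes an Enneper disk of the form
\begin{equation}\label{disk}
t=t_0+g\cdot(y-y_0)+\tfrac12\kappa|y-y_0|^2+O(|y-y_0|^3).
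\end{equation}
The minimal surface equation determines $\kappa$, which is close to $H/4$. Thus $\kappa$ lies in an interval $[\kappa_-,\kappa_+]$ of positive numbers, with $\kappa_+/\kappa_-$ bounded in terms of $\Gamma$. For small $\delta$ put
\[
T=10\delta\sqrt{\kappa_+},\qquad \sigma=\frac{\delta\kappa_-}{100\sqrt{\kappa_+}},\qquad
\Omega=\{|t|\leq2T\}\cup\{|v|\leq\tfrac75a\eta,\ -a^2\eta\leq t\leq0\}.
\]
We call the second set the {\it box}. The region $\Omega$ is a solid torus. It meets $M$ in a collar of $\beta$ which enters through a side of the box.

\step{2} We plan the sheets. The {\it depth} of the disk \eqref{disk} is $D=|g|^2/2\kappa$. We use the part of the disk below level $t_0+2\delta^2$, and we call the part below $t_0+\delta^2$ its {\it facet}.

Each of our disks will be either {\it small}, meaning $D\leq\delta^2$, or {\it large}, in which case it lies over the box and has diameter $O(a\eta)$. In both cases the cubic term and the variation of $\kappa$ are relatively negligible, in the first because $\delta$ is small and in the second because $a$ and $\eta$ are. So the facet is, after rescaling, smoothly close to a paraboloid over a round disk of radius
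\[
\rho=\sqrt{2(D+\delta^2)/\kappa}.
\]
Its slope on the boundary is close to $\kappa\rho$. Note that $\sigma\leq\kappa_-\rho/100$.

Foliate the exterior of the facet by nearly round curves $c_r$ of radius $r\geq\rho$, starting with its boundary and exactly round for $r\geq2\rho$. Placing $c_r$ at level $t_0+\delta^2+\sigma(r-\rho)$ gives a cone. It is strictly mean convex, since its Hessian in $y$ is at most about $\kappa_-/100$.

Choose level curves of the cone, between $h/2$ and $h$ apart in level, until level $T$ is passed. For small $h\ll\delta^2$, the contraction principle on thin strips shows that consecutive curves bound strictly stable minimal annuli. These are graphs over the cone with gradient $O(h)$. By the maximum principle and Hopf's lemma, they lie below the cone and meet it at positive angles. One value of $h$ serves all the cones, because their geometry is uniformly bounded once $\delta$ is fixed.

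The facet and these bands form the {\it planned sheet} of the disk. It is an embedded piecewise minimal graph whose creases are level curves. We continue $M$ in the same way, using the graph $t=\sigma y_2$ over $v\geq0$ in place of a cone.

At a point $p$ of a crease, let $E_p$ be the disk \eqref{disk} with the normal $n(p)$ of \S3.1. Its slope $g$ is normal to the crease and close to the average of the two adjacent slopes. So $|g|$ is close to $\sigma$ between two bands, and $|g|\leq0.52\,\kappa\rho$ on the boundary of a facet. Over a point $y$ of a crease of radius $r$, the disk $E_p$ therefore lies above the crease by at least
\[
\tfrac12\bigl(0.9\,\kappa-1.1\,|g|/r\bigr)|y-y_0|^2\ \geq\ \tfrac1{10}\kappa|y-y_0|^2 .
\]
On the continuation of $M$ this holds with $r=\infty$. Hence \eqref{clear} is satisfied.

The disks $E_p$ receive planned sheets of their own, and so on. We check that this process stays in $\Omega$.
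\begin{itemize}
\item A disk born between two bands is small. A disk born on the boundary of a facet of depth $D$ has depth at most $(D+\delta^2)/3$. So large disks occur only in the first $O(\log(1/\delta))$ generations, and they stay below level $T/2$.
\item The disks born on $\beta$ have $\partial_vt\approx a/2$ and $\kappa\approx1/4\eta$. They have depth about $a^2\eta/6$, and their facets reach back to about $v=-4a\eta/3$. Each later large facet projects within $O(\delta)$ of its parent, by the last inequality. So all large disks lie over the box and above its bottom.
\item Each generation raises the level of birth by at least $\delta^2/2$, so there are at most $2T/\delta^2+1$ generations. Small facets have radius at most about $2\delta/\sqrt{\kappa_-}$, and cones rise with slope $\sigma$. So the lateral distance covered by any line of descent is at most $C\kappa_+/\kappa_-$.
\end{itemize}
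We choose $\ell$ much larger than this last bound. Then no sheet reaches $|v|=\ell$, and no cone wraps around $\beta$.

\step{3} We realize the sheets. Apply Theorem~\ref{crease} to one crease at a time, working outward on each sheet. The actual crease is an analytic curve on the current surface near the planned one, and the next band adjusts to it by strict stability. As soon as a flap is created, we cut it at the top of its facet and fix its planned sheet. All conditions in Step 2 are open, so they persist if the approximations are close enough. The process ends, since the branching is finite and the number of generations is bounded.

We give each crease its own level. When a row of necks is built, we reserve a short closed interval of levels around it, outside which the new surface is $C^1$-close to the planned sheets. The interval contains no other planned level, and later levels are chosen to avoid it. This is possible if we keep the total reserved length below $h/10$ and allow the top of a facet to be lowered by less than $h$.

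Hence, near a new crease, all other existing or planned sheets are smooth graphs of small slope. By Lemma~\ref{generic}, and by moving the planned bands slightly, we put them in general position. We choose the crease so that each of its points lies on at most one of them. By (3) and (4) of Theorem~\ref{crease}, each new neck has a cut circle which misses all these sheets and the other flaps of its row. The bands planned for those flaps lie at higher levels, so the circle misses them too. All later approximations are taken close enough to preserve this.

We obtain an immersed minimal surface, divided by the chosen circles into embedded pieces $P_0\supset M,P_1,\dots,P_k$, numbered in order of creation. The piece $P_j$ is attached to its parent along a circle $\Delta_j$, and
\begin{equation}\label{order}
\Delta_j\cap P_i=\emptyset\qquad\text{if $i<j$ and $P_i$ is not the parent of $P_j$.}
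\end{equation}
All the new boundary lies above level $T$.

\step{4} We remove the intersections. Cut the surface at an unreserved level in $(19T/20,T)$, and discard the pieces born above it.

Suppose that $P_0\cup\dots\cup P_{j-1}$ has been replaced by an embedded surface. By \eqref{order}, its intersection with $P_j$, apart from the common circle $\Delta_j$, stays away from every $\Delta_i$ with $i\geq j$. Apply Lemma~\ref{generic} and lower the top level slightly. The intersection is now a compact one-manifold of transverse double points, with endpoints on the top level. The half-sheets are not permuted, since $P_j$ is two-sided and distinct from the other surface. The arcs can be closed up just above the top level. So Theorem~\ref{desing} makes the union embedded, and a close approximation preserves \eqref{order} for the later pieces.

After $k$ steps the whole surface is embedded. We keep the component containing the old surface, and let $F$ be its part in $\Omega$. This is a properly embedded surface in the solid torus obtained by cutting $\Omega$ at the top level. A loop in $F$ is one-sided exactly when its intersection number with $F$ is odd. But the homology of the solid torus is generated by a curve near $v=\ell$, which misses $F$. So $F$ is orientable.

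\step{5} We estimate lengths. Let $\alpha=4\delta\sqrt{\kappa_+}$, and work in the slab $T/2\leq t\leq19T/20$. All facets which meet it are small. So before Step 4 the surface satisfies $|\nabla t|<\alpha$ outside the set $K_0$ of points at reserved levels.

For a compact set $K$, let $\tau(K)$ be the least time in which a path of speed at most one can cross the slab, subject to $|\dot t|\leq\alpha$ almost everywhere outside $K$. Then
\[
\tau(K_0)\geq(9T/20-h/10)/\alpha>1 .
\]
Suppose that $\tau(K)>1$ and that $|\nabla t|<\alpha$ on the current surface outside the interior of $K$. The next double curve $\gamma$ lies on this surface. At almost every time at which a path is on $\gamma$, its velocity is tangent to $\gamma$. Hence $\tau(K\cup\gamma)=\tau(K)$. By the Arzel\`a-Ascoli theorem, $\tau(K')>1$ for some compact neighborhood $K'$ of $K\cup\gamma$. We desingularize inside $K'$ and replace $K$ by $K'$.

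At the end, every unit speed path in $F$ is admissible for the last set $K$ while it is in the slab. A path from the attaching curve to the top level crosses the slab, so it has length greater than $1$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[\bf Proof of Theorems \ref{main} and \ref{jordan}]
We describe one round of the construction, and then iterate it.

\step{1} Let $M$ be a compact embedded minimal surface, $\beta$ a boundary component, and $U$ the tube of small radius $\epsilon$ around $\beta$. Remove a small disk from $M\cap U$. Apply Theorem~\ref{key} to $\beta$, and then to the boundary of the hole. This replaces a collar of $\beta$ by a connected orientable surface in $U$, whose outer boundary is at distance greater than $1$ from the attaching curve.

We make the outer boundary connected by Lemma~\ref{bridge}. It lies on the top levels of the two scrolls. In each normal disk of a scroll, the top level can be reached from outside without crossing the surface. So nearby boundary points are joined, in the complement of the surface in $U$, by arcs of diameter $O(\epsilon)$.

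Cut $U$ by meridian disks into pieces of diameter $O(\epsilon)$. The oriented outer boundary is homologous to $\beta$, so it crosses each disk algebraically once. Orientation preserving bridges between opposite crossings turn back all strands but one at each disk. Further such bridges join the resulting small closed curves to the remaining strand. The outer boundary is now a single curve which, suitably parametrized, is uniformly $O(\epsilon)$-close to $\beta$.

\step{2} Let $\mathcal M$ be as in Theorem~\ref{main}. Choose an exhaustion by compact connected surfaces $\mathcal M_n$, starting with a disk, such that each component $G$ of $\overline{\mathcal M_{n+1}\setminus\mathcal M_n}$ meets $\mathcal M_n$ in exactly one curve and has at least one other boundary curve. Then $G$ is obtained from a collar by attaching bands.

Let $M_1$ be a flat disk. Given $M_n$, let $U_n$ be the union of the closed tubes of radius $\epsilon_n$ around its boundary curves, with $U_n$ in the interior of $U_{n-1}$. Apply Step 1 in each tube. Then use Lemma~\ref{bridge}, close to the new boundary curve, to attach the bands of the corresponding $G$. This gives $M_{n+1}$, in which $G$ appears with finitely many additional orientable handles.

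\step{3} We let the $\epsilon_n$ and the perturbations decrease so fast that the $M_n$ converge smoothly to an injective minimal immersion of a surface $\Sigma$, and that each layer built in Step 1 keeps width greater than $1/2$. A divergent path crosses infinitely many layers, so $\Sigma$ is complete. It is clearly bounded. Outside $U_n$ it is a small perturbation of part of the compact embedded surface $M_n$. So it is properly embedded in the complement of $\bigcap U_n$, and in particular it is embedded.

The additional handles do not change the space of ends, the set of nonorientable ends, or the orientability class. All ends of both $\Sigma$ and $\mathcal M$ have infinite genus. By the classification of open surfaces (\cite{Ric63}), $\Sigma$ is diffeomorphic to $\mathcal M$. This proves Theorem~\ref{main}.

\step{4} For Theorem~\ref{jordan} we start from $M_1=M$ and use only Step 1. Successive boundary curves are uniformly $O(\epsilon_n)$-close, and $\epsilon_n$ is chosen after $\partial M_n$. So we can make them converge to disjoint Jordan curves, whose union is $\bigcap U_n=\overline\Sigma\setminus\Sigma$. This set is covered by $C\operatorname{Length}(\partial M_n)/\epsilon_n$ balls of radius $2\epsilon_n$. If we also require $\epsilon_n^{1/n}\operatorname{Length}(\partial M_n)\leq1$, it has Hausdorff dimension one.
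\end{proof}

\begin{rem}[On the additional handles]
We have no bound on the number of handles added in one round. They cannot be avoided altogether: otherwise Theorem~\ref{jordan}, applied to a disk, would contradict \cite{CM08}. They are the only reason for the hypothesis on the ends in our proof of Theorem~\ref{main}.
\end{rem}

\begin{thebibliography}{ADFL15}

\bibitem[ADFL15]{ADFL15} A. Alarc\'on, B. Drinovec Drnov\v sek, F. Forstneri\v c and F. J. L\'opez, {\it Every bordered Riemann surface is a complete conformal minimal surface bounded by Jordan curves}, Proc. London Math. Soc. {\bf 111} (2015).

\bibitem[AFL20]{AFL20} A. Alarc\'on, F. Forstneri\v c and F. J. L\'opez, {\it New complex analytic methods in the study of non-orientable minimal surfaces in $\R^n$}, Mem. Amer. Math. Soc. {\bf 264} (2020).

\bibitem[AM26]{AM26} S. Aryan and A. D. McWeeney, {\it On the Calabi-Yau conjectures for minimal hypersurfaces in higher dimensions}, arXiv:2602.16048.

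\bibitem[CM08]{CM08} T. H. Colding and W. P. Minicozzi II, {\it The Calabi-Yau conjectures for embedded surfaces}, Ann. of Math. {\bf 167} (2008).

\bibitem[Cos11]{Cos11} B. Coskunuzer, {\it Non-properly embedded minimal planes in hyperbolic 3-space}, Commun. Contemp. Math. {\bf 13} (2011).

\bibitem[FMM12]{FMM12} L. Ferrer, F. Mart\'{\i}n and W. H. Meeks III, {\it Existence of proper minimal surfaces of arbitrary topological type}, Adv. Math. {\bf 231} (2012).

\bibitem[HS79]{HS79} R. Hardt and L. Simon, {\it Boundary regularity and embedded solutions for the oriented Plateau problem}, Ann. of Math. {\bf 110} (1979).

\bibitem[HW15]{HW15} Z. Huang and B. Wang, {\it Counting minimal surfaces in quasi-Fuchsian three-manifolds}, Trans. Amer. Math. Soc. {\bf 367} (2015).

\bibitem[Kap97]{Kap97} N. Kapouleas, {\it Complete embedded minimal surfaces of finite total curvature}, J. Differential Geom. {\bf 47} (1997).

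\bibitem[Kap11]{Kap11} N. Kapouleas, {\it Doubling and desingularization constructions for minimal surfaces}, arXiv:1012.5788.

\bibitem[KS96]{KS96} R. Kusner and N. Schmitt, {\it The spinor representation of surfaces in space}, arXiv:dg-ga/9610005.

\bibitem[MN07]{MN07} F. Mart\'{\i}n and N. Nadirashvili, {\it A Jordan curve spanned by a complete minimal surface}, Arch. Ration. Mech. Anal. {\bf 184} (2007).

\bibitem[MPR21]{MPR21} W. H. Meeks III, J. P\'erez and A. Ros, {\it The embedded Calabi-Yau conjecture for finite genus}, Duke Math. J. {\bf 170} (2021).

\bibitem[MR91]{MR91} S. Montiel and A. Ros, {\it Schr\"odinger operators associated to a holomorphic map}, Lecture Notes in Math. {\bf 1481}, Springer, 1991.

\bibitem[Nad96]{Nad96} N. Nadirashvili, {\it Hadamard's and Calabi-Yau's conjectures on negatively curved and minimal surfaces}, Invent. Math. {\bf 126} (1996).

\bibitem[Ric63]{Ric63} I. Richards, {\it On the classification of noncompact surfaces}, Trans. Amer. Math. Soc. {\bf 106} (1963).

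\bibitem[Tra12]{Tra12} M. Traizet, {\it A minimal surface with unbounded curvature}, Math. Ann. {\bf 353} (2012).

\bibitem[Whi65]{Whi65} G. B. Whitham, {\it A general approach to linear and non-linear dispersive waves using a Lagrangian}, J. Fluid Mech. {\bf 22} (1965).

\bibitem[Yau00]{Yau00} S.-T. Yau, {\it Review of geometry and analysis}, Mathematics: Frontiers and Perspectives, Amer. Math. Soc., 2000.

\end{thebibliography}
\end{document}
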